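# Minimal self-joinings of the BCZ map and rigidity of gap processes in circle packings

Claude

*Autonomous unpublished manuscript*

**Abstract.** The gaps between Farey fractions, and between tangencies in the circle packings of Rudnick and Zhang, are generated by return maps of horocycle flows. We classify all joinings, of all orders, of these maps, for all non-uniform lattices. In particular, the Boca–Cobeli–Zaharescu map has minimal self-joinings and is mixing of all orders. It follows that Farey gaps at arbitrary diverging lags are asymptotically independent, and that the gap process of a packing determines the circles tangent to the base circle up to a Möbius transformation.

## 1. Introduction

Hall [Ha] found the limiting distribution of a gap between Farey fractions. Rudnick and Zhang [RZ] did the same for the tangencies on a fixed circle of a packing generated by reflections, and proved that the answer is conformally invariant. We study the whole sequence of gaps. For Farey fractions it is generated by the BCZ map [BCZ]
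$$(a,b)\mapsto\Big(b,\Big\lfloor\frac{1+a}{b}\Big\rfloor b-a\Big),\qquad 0<a,b\le 1<a+b .$$

**Previous results.** Athreya and Cheung [AC] identified this map as a return map of the horocycle flow, proved that it is ergodic with zero entropy, and asked whether it is mixing. Cheung and Quas [CQ] proved weak mixing, and Artiles [Ar] extended this to lattice surfaces. Artiles, Best and Bordignon [ABB] recently proved that the classical BCZ map is mixing. To my knowledge, higher-order mixing, joinings, factors and the isomorphism problem have remained open, even in the classical case.

**Setting.** Let $G=SL_2(\mathbb R)$. A *cusp set* is a nonempty set $\Lambda\subset\mathbb R^2\setminus\{0\}$ which is closed and discrete in $\mathbb R^2$, is a finite union of orbits of a lattice in $G$, and meets each line through $0$ in a pair $\pm v$ or not at all. Two cusp sets are *equivalent* if a linear map of positive determinant carries one to the other.

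The stabilizer $\Gamma$ of $\Lambda$ is a non-uniform lattice. Let $X=\{g\Lambda:g\in G\}\cong G/\Gamma$, with Haar probability measure $m$. The mean number of points of $x\in X$ in a region is a constant times its area [Ve]. Unless stated otherwise, we dilate $\Lambda$ so that this constant is $2$. Equivalent cusp sets then have the same $X$. Put
$$h_t=\begin{pmatrix}1&0\\-t&1\end{pmatrix},\qquad \Sigma=\{x\in X:\ x\cap((0,1]\times\{0\})\ne\emptyset\}.$$
Let $T=T_\Lambda$ be the first return map of $h_t$ to $\Sigma$, and $\mu$ the invariant probability measure induced by $m$. The mean return time is $1$. When $\Lambda$ is the set of primitive integer vectors, $T$ is isomorphic to the BCZ map [AC].

A *joining* of measure-preserving maps $T_1,\dots,T_p$ is a $T_1\times\dots\times T_p$-invariant probability measure with the given marginals. Two maps are *disjoint* if their only joining is the product measure.

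**Theorem A.** *Let $\Lambda_1,\dots,\Lambda_p$ be cusp sets, and let $(x_1,\dots,x_p)$ be distributed according to an ergodic joining of $T_{\Lambda_1},\dots,T_{\Lambda_p}$. Then the coordinates split into mutually independent blocks with the following property. If $i,j$ lie in the same block, then $\Lambda_i$ and $\Lambda_j$ are equivalent, and $x_j=T^{k_{ij}}x_i$ almost surely for some integer $k_{ij}$.*

So every $T_\Lambda$ has *minimal self-joinings of all orders*. The BCZ map is thus more rigid than the horocycle flow on the modular surface, which has infinitely many exotic self-joinings coming from Hecke correspondences.

**Corollary B.** *For every cusp set:*

1. *$T$ is mixing of all orders.*
2. *$T$ has no nontrivial proper factors and commutes only with its powers. Its distinct positive powers are disjoint.*
3. *Sarnak's Möbius disjointness holds: $\sum_{n\le N}\mathrm{M\ddot ob}(n)f(T^nx)=o(N)$ for every $x\in\Sigma$ and every bounded, $\mu$-a.e. continuous $f$.*

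*Moreover, the maps attached to inequivalent cusp sets are disjoint.*

Now suppose that $\Lambda$ contains a vertical vector. Let $(\xi_n)_{n\in\mathbb Z}$ list the set $\{v/u:(u,v)\in\Lambda,\ 0<u\le Q\}$ in increasing order. Let $N_Q$ be the number of these points in one minimal period of $\xi\mapsto h_\xi\Lambda$. After rescaling $Q$, this covers the Farey fractions of order $Q$ and the tangencies of bounded curvature in the generalized Ford packings of [RZ].

**Theorem C.** *Let $n_1(Q),\dots,n_p(Q)$ be any integers with $\operatorname{dist}(n_i-n_j,N_Q\mathbb Z)\to\infty$ for $i\neq j$. Fix a bounded interval $I$ of positive length, and choose $n$ uniformly subject to $\xi_n\in I$. As $Q\to\infty$, the gaps*
$$Q^2(\xi_{n+n_i+1}-\xi_{n+n_i}),\qquad i=1,\dots,p,$$
*converge jointly in law to independent copies of the return time.*

Mixing gives only the iterated limit in which $Q\to\infty$ first. In Theorem C the lags may grow at any rate, up to the length of the whole sequence.

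For a packing of [RZ], place the base circle at $\mathbb R$ and the packing in the upper half-plane. Let $\mathcal P_0$ be the family of circles tangent to the base. Its *gap process* is the stationary limit of the sequence of normalized gaps. We obtain a converse to conformal invariance.

**Corollary D.** *The gap processes of two such packings have the same law if an element of $PSL_2(\mathbb R)$ carries $\mathcal P_0$ to $\mathcal P_0'$. Otherwise they are disjoint, and in particular not isomorphic.*

For example, the three packings computed in [RZ] have pairwise disjoint gap processes, since their conformally invariant densities of tangencies differ.

**Method.** Nearby orbits of $T$ slip by one step whenever one hits $\Sigma$ and the other narrowly misses it. This mechanism underlies [CQ] and [ABB]. Excursions into the cusp make the slips come in bursts, which obstructs Ratner's shearing argument [R1]. The main new step, Proposition 6, replaces that argument by one based on Bessel's inequality. We then adapt Ratner's renormalization method for time changes [R2] to our discontinuous, unbounded return time, and eliminate the remaining algebraic joinings by a cohomological argument.

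## 2. Preliminaries

Implied constants may depend on the cusp sets, on test functions, and on constants named $C$. Two points of $X$ are *$\theta$-close* if they differ by some $g\in G$ with $\|g-\mathrm{Id}\|<\theta$.

**The section.** For each $\Gamma$-orbit in $\Lambda$, choose $g_i\in G$ taking one of its vectors to $(1,0)$. Then $\Sigma$ is the disjoint union of finitely many cylinders
$$\Big\{\begin{pmatrix}u&u\alpha\\0&1/u\end{pmatrix}g_i\Lambda:\ 0<u\le1,\ \alpha\in\mathbb R/w_i\mathbb Z\Big\}.$$
The measure $\mu$ is proportional to $u\,du\,d\alpha$, and $dm=d\mu\,dt$ in flow coordinates. Let $\Sigma^\circ=\{u<1\}$. The map $T$ is ergodic because the flow is.

A *hit* of $x\in X$ is a time $t$ with $h_tx\in\Sigma$. We number the hits $t_n(x)$ so that $t_0\le0<t_1$. Since small cusp neighbourhoods are disjoint, non-parallel vectors of $\Lambda$ have determinant at least some $c_0>0$ in absolute value. Hence hits are $c_0$-separated, and
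$$\int_0^{c_0}(h_s)_*\mu\,ds\le m.\tag{1}$$

**Nearby orbits.** Put
$$a_R=\begin{pmatrix}R^{1/2}&0\\0&R^{-1/2}\end{pmatrix},\qquad b(\varepsilon,\delta)=\begin{pmatrix}1+\varepsilon&\delta\\0&(1+\varepsilon)^{-1}\end{pmatrix}\quad(\varepsilon>-1).$$
The matrices $b(\varepsilon,\delta)$ form a group $B$, and nearby points of $\Sigma$ differ by small elements of $B$. We have $a_Rh_t=h_{t/R}a_R$ and $a_Rb(\varepsilon,\delta)=b(\varepsilon,R\delta)a_R$, and
$$h_{\sigma(t)}\,b(\varepsilon,\delta)=b(\varepsilon+\delta t,\delta)\,h_t,\qquad \sigma(t)=\frac{t}{(1+\varepsilon)(1+\varepsilon+\delta t)}.\tag{2}$$

Define a point set in the $(t,r)$-plane by
$$P(x)=\{(v/u,\ 1/u-1):(u,v)\in x,\ u>0\}.$$
Under $m$ it has intensity $2(1+r)^{-3}dt\,dr$. The hits of $x$ are the times of the points with $r\ge0$. Applying $b(\varepsilon,\delta)$ to a vector gives the following rule.

> **(W)** On a time interval where $|\varepsilon+\delta t|\le\frac12$, the hits of $b(\varepsilon,\delta)x$ are the numbers $\sigma(t)$ for which $(t,r)\in P(x)$ and $r\ge\varepsilon+\delta t$.

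In particular, $T$ is continuous at $x$ if $x,Tx\in\Sigma^\circ$, and so almost everywhere.

We also use an elementary fact about polynomials.

> **(P)** If $q\neq0$ has degree at most $2$ and $I$ is an interval, then $\{t\in I:|q(t)|\le\theta\sup_I|q|\}$ lies in two intervals of length $O(\theta^{1/2}|I|)$.

**Height.** Let $\operatorname{ht}(x)=\min\{\|g\|^2:x=g\Lambda\}$. This is the exponential of the distance to a base point of the hyperbolic surface. We have $\operatorname{ht}(gx)\le\|g\|^2\operatorname{ht}(x)$ and $m(\operatorname{ht}>H)\ll1/H$. By (1),
$$\mu\{x:\operatorname{ht}(a_Rx)>H\}\ll1/H\qquad(R\ge1).\tag{3}$$
Since $\Gamma$ is discrete,
$$gx=x,\ g\ne\mathrm{Id}\quad\Longrightarrow\quad\|g-\mathrm{Id}\|\gg1/\operatorname{ht}(x).\tag{4}$$

**Two external results.** Strömbergsson's theorem [St, Theorem 1] implies that, for some $\kappa_0>0$, all $x\in X$, all $R\ge10$ and all $F$ with bounded derivatives up to order four,
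$$\Big|\frac1R\int_0^RF(h_tx)\,dt-m(F)\Big|\ll\|F\|_{C^4}\Big(\frac{\operatorname{ht}(a_Rx)}R\Big)^{\kappa_0}.\tag{5}$$

Ratner's joinings theorem [R1] states that an ergodic joining of the horocycle flows on $G/\Gamma$ and $G/\Gamma'$, other than the product, is carried by a set
$$\{(g\Gamma,\ h_sgg_0\Gamma'):g\in G\},\tag{6}$$
where $s\in\mathbb R$ and $g_0\Gamma'g_0^{-1}$ is commensurable with $\Gamma$. Only countably many $g_0$ occur, because $\pm g_0$ is determined by the isomorphism it induces between finite-index subgroups.

## 3. Counting and mixing

**Lemma 1.** *For all sufficiently small $\kappa>0$ the following holds. Let each of $f,f'$ be the constant $1$ or belong to $C_c^\infty(\Sigma^\circ)$. Suppose that $R\ge1$, $\operatorname{ht}(a_Rx)\le CR^\kappa$ and $0\le k\le R^\kappa$. Then for every interval $I\subset[-CR,CR]$,*
$$\sum_{t_n\in I}f(h_{t_n}x)f'(h_{t_{n+k}}x)=|I|\int f\cdot f'\circ T^k\,d\mu+O(R^{1-\kappa}).$$
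*In particular, $t_n(x)=n+O(R^{1-\kappa})$ for $|n|\le CR$.*

*Proof.* We may assume that $R$ is large and $|I|\ge R^{1-\kappa}$. Set $F(h_sz)=c_0^{-1}f(z)f'(T^kz)$ for $z\in\Sigma$ and $0\le s<c_0$, and $F=0$ elsewhere. The sum equals $\int_IF(h_tx)\,dt+O(1)$.

Let $\theta$ be small and $K=\theta^{-1/3}$. Exclude the points $y\in X$ for which one of the following holds:

- $P(y)$ has a point with $|t|\le K$ and $|r|\ll\theta K$;
- $y$ has a hit within $O(\theta)$ of $0$ or $-c_0$;
- $y=h_sz$ as above, with $t_k(z)>K$.

Since $\int t_k\,d\mu=k$, the excluded set has measure $O(\theta K^2+\theta+k/K)$. For every other $y$, (W) and (2) show that $F$ varies by $O(\theta K)$ on the points $O(\theta)$-close to $y$.

Smoothing the local supremum and infimum of $F$ therefore gives $F^-\le F\le F^+$ with $\|F^\pm\|_{C^4}\ll\theta^{-4}$ and $m(F^+-F^-)\ll(k+1)\theta^{1/3}$.

At the left endpoint $t$ of $I$ we have $a_{|I|}h_t=a_{|I|/R}h_{t/R}a_R$, so $\operatorname{ht}(a_{|I|}h_tx)\ll R^{2\kappa}$. Apply (5) to $F^\pm$ with $\theta=R^{-6\kappa}$. The error in the average is $O(R^{-\kappa}+R^{24\kappa-\kappa_0(1-3\kappa)})$, which is $O(R^{-\kappa})$ for small $\kappa$. ∎

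We fix $\kappa<1/10$ that works for the finitely many cusp sets under discussion.

In the next two lemmas, $\tilde\Gamma$ is any lattice containing $-\mathrm{Id}$, the point $g\in G/\tilde\Gamma$ is Haar distributed, and cusp sets need not be normalized. Related second moment formulas appear in [BF] and [ABB].

**Lemma 2.** *Let $\Lambda_1,\Lambda_2$ be $\tilde\Gamma$-invariant cusp sets. Let $I\times J$ be a rectangle with $|I|\ge1$ and $J\subset[-\frac12,\frac12]$, and let $\lambda_i$ be the expected number of points of $P(g\Lambda_i)$ in it. The expected number of pairs in the rectangle, consisting of a point of $P(g\Lambda_1)$ and a strictly later point of $P(g\Lambda_2)$, is*
$$\tfrac12\lambda_1\lambda_2\big(1+O(|I|^{-\kappa})\big).$$

*Proof.* We may assume that $\Lambda_1$ is the orbit of $(1,0)$, with cusp width $w$. Unfold the sum over $\Lambda_1$. Given that the first vector is $(u,tu)$, we have
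$$g=h_{-t}\begin{pmatrix}u&u\alpha\\0&1/u\end{pmatrix},$$
with $\alpha$ uniform modulo $w$. A vector $(v_1,v_2)\in\Lambda_2$ with $v_2>0$ is sent to one with first coordinate $u'=u(v_1+\alpha v_2)$ and slope $t+v_2/(uu')$. As $v_1$ runs through a class modulo $wv_2$, the values $u'$ have intensity $du'/(uwv_2)$.

The classes with $v_2\le Y$ correspond to the points of $\Lambda_2$ in the triangle $0<v_2\le Y$, $0\le v_1<wv_2$. After a fixed linear change of variables, these points are the hits of some $a_{Y^2}^{-1}x$, with $x$ fixed, in an interval of length $\asymp Y^2$. By Lemma 1 their number is $cwY^2/2+O(Y^{2-2\kappa})$, where $c$ is the mean density of $\Lambda_2$. Partial summation gives
$$\sum_{\text{classes},\ v_2\le Y}\frac1{wv_2}=cY+O(Y^{1-2\kappa}).$$
Take $Y=Suu'$. The second points with time in $(t,t+S]$ then have conditional intensity $(cSu'+O(S^{1-2\kappa}))\,du'$. Their unconditional intensity is $cSu'\,du'$. Integrating over $u'$, $u$ and $t$ proves the lemma. ∎

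Let $Z(x)=\#(P(x)\cap(I\times J))$ and $\lambda=m(Z)$. For $0\le s\le c_0$, the determinant bound gives $Z(h_sx)=Z(x)+O(1)$. So Lemma 2 and (1) yield
$$\int(Z-\lambda)^2\,d\mu\ll1+\lambda+\lambda^2|I|^{-\kappa}.\tag{7}$$

The next lemma extends the weak mixing argument of [CQ].

**Lemma 3.** *Let $O_1,\dots,O_p$ be distinct cusp sets, each a single $\tilde\Gamma$-orbit. Let $N_j(g,t)$ count the hits of $gO_j$ in $(0,t]$. Suppose that a measurable $\varphi:G/\tilde\Gamma\to S^1$ satisfies, for each $t>0$,*
$$\varphi(h_tg)=\exp\Big(i\sum_j\theta_jN_j(g,t)\Big)\varphi(g)\quad\text{a.e.}$$
*Then every $\theta_j$ lies in $2\pi\mathbb Z$.*

*Proof.* Fix a small $A>0$. Let $b=b(A/R,0)$, and let $Z_j$ count the points of $P(gO_j)$ in $(0,R]\times[0,A/R)$. By (2) and (W),
$$\exp\Big(i\sum_j\theta_jZ_j\Big)=\frac{\varphi(h_Rg)}{\varphi(bh_Rg)}\cdot\frac{\varphi(bg)}{\varphi(g)}.$$
The right side tends to $1$ in measure as $R\to\infty$, because $b\to\mathrm{Id}$.

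Parallel vectors from distinct orbits have a fixed length ratio different from $1$. So for large $R$, no two of the points counted have the same time. By Lemma 2, the probability that $Z_j=1$ and all other $Z_l$ vanish is at least
$$\mathbb EZ_j-\mathbb EZ_j(Z_j-1)-\sum_{l\ne j}\mathbb EZ_jZ_l\ge cA-O(A^2),$$
with $c>0$. For small $A$ this is positive and independent of $R$. Hence $e^{i\theta_j}=1$. ∎

**Proposition 4.** *Every $T_\Lambda$ is mixing.*

For the classical BCZ map this is the theorem of [ABB].

*Proof.* Extend an eigenfunction of $T$ to $X$ by evaluating it at $h_{t_0(x)}x$. Lemma 3 shows that its eigenvalue is $1$, so $T$ is weakly mixing. It therefore suffices to show that every limit $\rho$ of $(\mathrm{Id},T^n)_*\mu$, as $n\to\infty$, is absolutely continuous with respect to $\mu\times\mu$.

Fix $F\in C_c(\Sigma^2)$ with $0\le F\le1$, and large integers $A,J$. For $0\le\varepsilon<JA/n$, let $t_{n+k(x,\varepsilon)}$ be the time of the $n$th point of $P(x)$ with $t>0$ and $r\ge\varepsilon$. Put $b=b(\varepsilon,0)$. If $bx\in\Sigma$, then $T^n(bx)=bT^{n+k(x,\varepsilon)}x$. The substitution $x\mapsto bx$ has Jacobian $(1+\varepsilon)^2$, so uniformly in $\varepsilon$,
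$$\int F(x,T^nx)\,d\mu=\int F(x,T^{n+k(x,\varepsilon)}x)\,d\mu+o(1).$$

Divide the range of $\varepsilon$ into $J$ intervals of length $A/n$. Call one *occupied* if it contains the $r$-coordinate of a point of $P(x)$ with $0<t\le c_0n$. By (7), each is unoccupied with probability $O(1/A)+o(1)$.

The function $k(x,\cdot)$ is nondecreasing, and it increases across each occupied interval. Thus each of its values occurs in at most two occupied intervals. By (7) and the ergodic theorem, $k(x,\cdot)\le5JA$ outside a set of measure $O(1/A)+o(1)$. Averaging over $\varepsilon$ gives
$$\int F(x,T^nx)\,d\mu\le O(1/A)+\frac2J\sum_{k=0}^{5JA}\int F(x,T^{n+k}x)\,d\mu+o(1).$$

As $J\to\infty$, the middle term tends to $10A\,(\mu\times\mu)(F)$ uniformly in $n$. This follows from the mean ergodic theorem for product functions, and by approximation in general. Hence $\rho(F)\le O(1/A)+10A\,(\mu\times\mu)(F)$, with a constant independent of $F$. Since $A$ is arbitrary, $\rho$ is absolutely continuous. ∎

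## 4. Non-product joinings have finite fibres

For $b=b(\varepsilon,\delta)$, put $\|b\|_N=|\varepsilon|N+|\delta|N^2$. The next lemma shows that the slip between nearby orbits is approximately a quadratic polynomial. Its exceptional set does not depend on the perturbation $b$.

**Lemma 5.** *Fix $C$. Let $N$ be large and $1\le A\le N^{\kappa/2}$. Outside a set of measure $O(A^{-1/6})$, every $x\in\Sigma$ is $(N,A)$-regular in the following sense.*

*Suppose that $0\le j\le N$, that $b=b(\varepsilon,\delta)$ satisfies $\|b\|_N\le CA$, and that $bT^jx\in\Sigma$. Then there is an integer-valued function $k(n)$ on $2N<n\le3N$, constant on each of $O(A)$ intervals partitioning this range, such that*
$$k(n)=q(n)+O(A^{5/6}),\qquad q(n)=2\varepsilon(n-j)+\delta(n-j)^2.$$
*For all but $O(A)$ of these $n$, the points $T^{n-j}(bT^jx)$ and $T^{n+k(n)}x$ differ by an element of $B$ within $O(A/N)$ of the identity.*

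*Proof.* Let $M=\lceil A^{1/6}\rceil$. Cut $(0,4N]\times[-4CA/N,4CA/N]$ into an $M\times M$ grid. Each cell has mean count $\lambda\asymp A/M^2$. By (7),
$$\int\sum_{\rm cells}|Z-\lambda|\,d\mu\ll M\sqrt A\ll A^{2/3}.$$
So, using also (3), outside a set of measure $O(A^{-1/6})$ we have
$$\sum_{\rm cells}|Z-\lambda|\le A^{5/6},\qquad \operatorname{ht}(a_Nx)\le N^\kappa.\tag{8}$$
We include (8) in the definition of regularity. In particular, the whole grid contains $O(A)$ points.

Let $\ell(t)=\varepsilon+\delta(t-t_j)$. Among the points of $P(x)$ with time in $(t_j,s]$, let $D(s)$ be the number with $0\le r<\ell(t)$ minus the number with $\ell(t)\le r<0$. The boundaries of these regions meet $O(M)$ cells. Hence (8) gives
$$D(s)=2\int_{t_j}^s\ell(t)\,dt+O(A^{5/6})\qquad(t_j\le s\le4N).$$

Let $s_n$ be the time of the $(n-j)$th point after $t_j$ with $r\ge\ell(t)$, and put $k(n)=D(s_n)$. This function changes value $O(A)$ times. For all but $O(A)$ values of $n$, the point at time $s_n$ also has $r\ge0$, and then $s_n=t_{n+k(n)}$. The closeness assertion now follows from (W) and (2).

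Finally, Lemma 1 gives $s_n=n+O(N^{1-\kappa})$ and $t_j=j+O(N^{1-\kappa})$. Replacing $s_n-t_j$ by $n-j$ changes the integral by $O(AN^{-\kappa})=O(1)$. ∎

**Proposition 6.** *Let $\rho$ be an ergodic joining of $T$ with an invertible measure-preserving map $S$ of a standard probability space $Y$. If $\rho$ is not the product measure, then for some $d<\infty$ almost every conditional measure $\rho_y$ on $\Sigma$ is uniform on $d$ points.*

*Proof.* Choose real functions $f\in C_c^\infty(\Sigma^\circ)$ and $g\in L^\infty(Y)$, bounded by $1$, with
$$\mu(f)=0,\qquad\rho(f\otimes g)=2c>0.$$
Regard $Y$ as a compact metric space. By Egorov's theorem, there is a compact set $\mathcal G$ of positive measure on which the Birkhoff averages of $f\otimes g$ converge uniformly. For $N$ a power of $2$, put $A=N^{\kappa/2}$ and
$$E_N=\{(x,y)\in\mathcal G:\ (bx,y)\in\mathcal G\text{ for some }b\in B\text{ with }A\le\|b\|_N\le4A\}.$$
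We claim that
$$\rho(E_N)\ll A^{-1/24}.\tag{9}$$

Fix $(x,y)$ with $x$ being $(N,A)$-regular. Let $\mathcal J$ be the set of $0\le j\le N$ with $(T^jx,S^jy)\in E_N$. For each $j\in\mathcal J$, choose $b_j$ as in the definition of $E_N$, and let $k_j,q_j$ be given by Lemma 5. Write $\|q\|=\sup_{[0,3N]}|q|$. Then
$$q_j(j)=0,\qquad\|q_j\|\gg A.$$
Consider the vectors
$$V_j=\big(f(T^{n+k_j(n)}x)\big)_{2N<n\le3N},\qquad W=\big(g(S^ny)\big)_{2N<n\le3N},$$
with the inner product normalized by $1/N$. Since $(b_jT^jx,S^jy)\in\mathcal G$, we have $\langle V_j,W\rangle=2c+o(1)$. Here and below, $o(1)$ is uniform as $N\to\infty$.

Suppose that $\|q_i-q_j\|\ge A^{11/12}$. By (P), $|q_i(n)-q_j(n)|\ge A^{7/8}$ for all but $o(N)$ values of $n$. For these values, $|k_i(n)-k_j(n)|\gg A^{7/8}$. Split $(2N,3N]$ into $O(A)$ intervals on which both $k_i$ and $k_j$ are constant. Both are $O(A)$, so Lemma 1 applies on each interval and gives
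$$\langle V_i,V_j\rangle=\frac1N\sum_n\int f\cdot f\circ T^{|k_i(n)-k_j(n)|}\,d\mu+O(AN^{-\kappa}).$$
By Proposition 4, this is $o(1)$.

Choose a maximal subset $\mathcal J_0\subset\mathcal J$ whose polynomials are pairwise at distance at least $A^{11/12}$. For large $N$,
$$c^2|\mathcal J_0|^2\le\Big\|\sum_{i\in\mathcal J_0}V_i\Big\|^2\le|\mathcal J_0|+\tfrac12c^2|\mathcal J_0|^2.$$
Thus $|\mathcal J_0|\le2/c^2$.

By maximality and $q_j(j)=0$, each $j\in\mathcal J$ satisfies $|q_i(j)|<A^{11/12}$ for some $i\in\mathcal J_0$. So (P) gives $|\mathcal J|\ll NA^{-1/24}$. Integrating over $(x,y)$, and allowing $O(A^{-1/6})$ for the irregular points, proves (9).

The bounds (9) are summable over powers of $2$. Hence almost every point lies in only finitely many $E_N$.

If $b\ne\mathrm{Id}$ is small, then $N^{-\kappa/2}\|b\|_N$ starts below $1$, tends to infinity, and grows by a factor of at most $4$ when $N$ doubles. So it lies in $[1,4]$ for some power of two $N$, and this $N$ tends to infinity as $b\to\mathrm{Id}$. It follows that, for almost every $(x,y)\in\mathcal G$, the point $x$ is isolated in the fibre $\mathcal G_y$.

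A fibre has only countably many isolated points. Therefore the invariant function $\rho_y(\{x\})$ is positive on a set of positive measure. By ergodicity it is a positive constant. ∎

## 5. Joinings of two maps

For $g=h_wb(\varepsilon,\delta)$ with $\varepsilon,\delta$ small, define the *lifetime* of $g$ to be the supremum of the powers of two $L$ for which
$$|\varepsilon|+|\delta|L\le L^{-\kappa/2}.$$
It tends to infinity as $(\varepsilon,\delta)\to0$, and it is infinite exactly when $\varepsilon=\delta=0$. The following is a single-scale form of the basic lemma of [R2].

**Lemma 7.** *Fix $C\ge1$. Let $L$ be a large power of two, let $y,y'\in X$, and let $\mathcal S$ be a set of pairs $(t,t')$ such that:*

1. *$h_{t'}y'=gh_ty$ for some $g=h_wb$ of lifetime $L$ with $|w|\le C$;*
2. *$\operatorname{ht}(a_Lh_ty)\le CL^{\kappa/4}$;*
3. *any two pairs $(t,t'),(s,s')$ satisfy $|s-t|\le CL$ and $|(s'-t')-(s-t)|\le CL^{1-\kappa}$.*

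*Then the first coordinates of $\mathcal S$ lie in two intervals of length $O(L^{1-\kappa/4})$.*

*Proof.* Absorbing $w$ into $t'$, we may assume that every $g$ lies in $B$. Fix a pair $(t,t')$ with matrix $b(\varepsilon,\delta)$. Let $(s,s')$ be another pair, with matrix $b'$. Put $v=s-t$ and $w=s'-t'-\sigma(v)$, so that $w=O(L^{1-\kappa/2})$. By (2), the element
$$\gamma=b'^{-1}h_w\,b(\varepsilon+\delta v,\delta)$$
fixes $h_sy$. Moreover $a_L\gamma a_L^{-1}=\mathrm{Id}+O(L^{-\kappa/2})$. By hypothesis 2 and (4), $\gamma=\mathrm{Id}$, and so $w=0$.

Hypothesis 3 now gives $\sigma(v)-v=O(L^{1-\kappa})$, that is,
$$(2\varepsilon+\varepsilon^2)v+(1+\varepsilon)\delta v^2=O(L^{1-\kappa}).$$
Since the lifetime is less than $2L$, this polynomial has supremum $\gg L^{1-\kappa/2}$ on $[-CL,CL]$. Apply (P). ∎

Call $x$ *$C$-good* if $\operatorname{ht}(a_Lx)\le CL^{\kappa/4}$ for all $L\ge1$. Summing (3) over dyadic $L$ gives
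$$\mu\{x:a_Rx\text{ is not }C\text{-good}\}\longrightarrow0\quad\text{as }C\to\infty,\text{ uniformly in }R\ge1.\tag{10}$$

**Proposition 8.** *Theorem A holds for $p=2$.*

*Proof.* Let $\rho$ be an ergodic non-product joining of $T=T_\Lambda$ and $T'=T_{\Lambda'}$. Primes refer to the second system. By Proposition 6, the conditional measure over almost every $x\in\Sigma$ is uniform on a set $\Psi(x)\subset\Sigma'$ of $d$ points, and $\Psi(Tx)=T'\Psi(x)$.

**Step 1: renormalization.** By (1), the measures $(a_R\times a_R)_*\rho$ are tight on $X\times X'$. Fix a sequence $R\to\infty$ along which they converge to a measure $\nu$. Again by (1), the marginals of $\nu$ are absolutely continuous.

For $n=\lfloor tR\rfloor$ we have $a_RT^nx=h_{t_n(x)/R}a_Rx$, and $t_n(x)/R\to t$ almost everywhere. The same holds for $T'$. Hence $\nu$ is invariant under $h_t\times h_t$. By ergodicity its marginals are $m$ and $m'$, so it is a joining of the horocycle flows.

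**Step 2: $\nu$ is not the product.** Suppose that $\nu=m\times m'$. Choose $C$ and a compact set $K\subset\Sigma^\circ\times\Sigma'$ with
$$\rho(K)>1-\frac1{100(d+1)},$$
such that every $(x,y)\in K$ has $y\in\Psi(x)$ and both coordinates $C$-good. Fix $x_*\in X$ and distinct points $z_0,\dots,z_d\in X'$.

We will choose $\theta$ small, then $\omega<\theta$ small, then $R$ large. Implied constants in this step do not depend on these three parameters.

The fibres of $K$ have at most $d$ points. By compactness, if $\omega$ is small enough then:

> $(*)$ Among any $d+1$ points of $K$ whose first coordinates are $O(\omega)$-close, two have $\theta$-close second coordinates.

Since $\nu$ has full support, the ergodic theorem lets us choose, for large $R$, points $(x_i,y_i)\in\Sigma\times\Sigma'$, $0\le i\le d$, such that:

- $a_Rx_i$ is $\omega$-close to $x_*$, and $a_Ry_i$ is $\omega$-close to $z_i$;
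- at most $R/(10(d+1))$ of the points $(T^nx_i,T'^ny_i)$ with $|n|\le2R$ lie outside $K$.

Write $x_i=g_ix_0$, where $g_0=\mathrm{Id}$ and
$$g_i=h_{w_i}b(\varepsilon_i,\delta_i),\qquad |w_i|/R+|\varepsilon_i|+|\delta_i|R\ll\omega.$$
By (2), there are Möbius maps $\sigma_i$ with
$$h_{\sigma_i(t)}g_i=b(\varepsilon_i+\delta_it,\delta_i)h_t.\tag{11}$$
For $|t|\le3R$ they satisfy $\sigma_i(t)=t+O(\omega R)$, $\sigma_i'=1+O(\omega)$ and $\sigma_i''=O(1/R)$.

Let $t\in[0,R]$ be such that $h_tx_0$ lies in the projection of $K$. This projection is compact in $\Sigma^\circ$. So by (11), $\sigma_i(t)$ is a hit $t_{n_i}(x_i)$ for every $i$, where $n_i=n_i(t)$ and $|n_i|\le 2R$. For at least $R/2$ such times $t$, all the points $(T^{n_i}x_i,T'^{n_i}y_i)$ lie in $K$.

By $(*)$, there are fixed indices $i\ne j$ and a set $\mathcal T$ of $\gg R$ of these times at which $T'^{n_i}y_i$ and $T'^{n_j}y_j$ are $\theta$-close.

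Define $\hat y_i=g_i^{-1}y_i$ and $\tau_i(t)=\sigma_i^{-1}(t'_{n_i}(y_i))$, and similarly for $j$. By (11),
$$T'^{n_i}y_i=b(\varepsilon_i+\delta_i\tau_i,\delta_i)\,h_{\tau_i}\hat y_i.$$
So for $t\in\mathcal T$ and $1\le L\le R$,
$$h_{\tau_j(t)}\hat y_j=g(t)\,h_{\tau_i(t)}\hat y_i,\qquad g(t)=\mathrm{Id}+O(\theta),\qquad\operatorname{ht}(a_Lh_{\tau_i(t)}\hat y_i)\ll L^{\kappa/4}.\tag{12}$$

We check hypothesis 3 of Lemma 7. Put $\phi_i(t)=t'_{n_i}(y_i)-t_{n_i}(x_i)$. Lemma 1, applied at $x_i$ and $y_i$, gives $\phi_i=O(R^{1-\kappa})$. Applied at the good points $T^{n_i}x_i$ and $T'^{n_i}y_i$, it gives $\phi_i(s)-\phi_i(t)=O(L^{1-\kappa})$ for $s,t\in\mathcal T$ with $|s-t|\le L$. Now
$$\tau_i(t)-t=\sigma_i^{-1}\big(\sigma_i(t)+\phi_i(t)\big)-\sigma_i^{-1}\big(\sigma_i(t)\big).$$
By the derivative bounds, this quantity is $O(R^{1-\kappa})$. On a window of length $L\le R$ it varies by $O(L^{1-\kappa}+LR^{-\kappa})=O(L^{1-\kappa})$. The same holds for $j$.

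Lemma 7 therefore applies to the pairs $(\tau_i(t),\tau_j(t))$ in each window. Since $\mathcal T$ is $c_0$-separated, $g(t)$ has lifetime $L\le R$ for only $O(RL^{-\kappa/4})$ values of $t$. All lifetimes exceed some $L_0(\theta)$, which tends to infinity as $\theta\to0$. Summing over dyadic $L$, we see that for small $\theta$ some $g(t)$ has lifetime greater than $R$.

For that $t$, we have $a_Rg(t)a_R^{-1}=\mathrm{Id}+o(1)$ and $(\tau_i-\tau_j)/R=o(1)$. By (12), $a_R\hat y_i$ and $a_R\hat y_j$ are $o(1)$-close. But they are $O(\omega)$-close to the distinct points $z_i$ and $z_j$. For small $\omega$ this is a contradiction.

**Step 3: an algebraic relation for $\rho$.** By Step 2 and Ratner's theorem, there are $g_0$ and $S$ such that the union of the sets (6) over $|s|<S$ has $\nu$-measure $3c>0$.

Replace $\Lambda'$ by $g_0\Lambda'$, which does not change $X'$ or $T'$. Then $\tilde\Gamma=\Gamma\cap\Gamma'$ is a lattice. Let $\pi,\pi'$ be the finite coverings from $\tilde X=G/\tilde\Gamma$ to $X,X'$. Note that $\operatorname{ht}(\pi\tilde x)\asymp\operatorname{ht}(\pi'\tilde x)$. We claim that, with positive $\rho$-probability,
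$$y=h_s\pi'\tilde x\quad\text{for some }\tilde x\in\pi^{-1}(x)\text{ and }s\in\mathbb R.\tag{13}$$

Let $E$ be the set of $(x,y)$ such that $a_Rx$ and $a_Ry$ are $C$-good and
$$a_Ry=h_sb\,\pi'(a_R\tilde x)$$
for some $\tilde x\in\pi^{-1}(x)$, some $|s|<S$ and some $b\in B$ with $\|b-\mathrm{Id}\|<\theta$. The displayed condition puts $(a_Rx,a_Ry)$ in an open set of $\nu$-measure at least $3c$. By (10), we can fix $C$ so that, for each $\theta$, we have $\rho(E)\ge c$ for large $R$ in our sequence.

Let $E^L\subset E$ be the part on which $b$ can be chosen with finite lifetime $L$. Consider the visits of an orbit $(T^nx,T'^ny)$ to $E^L$ for $0\le n\le LR$. The lifts of $T^nx$ are the points $h_{t_n(x)}\tilde x$ with $\tilde x\in\pi^{-1}(x)$, so we may sort the visits according to $\tilde x$.

For each $\tilde x$, apply Lemma 7 to the points $\pi'(a_R\tilde x)$ and $a_Ry$ and the pairs $(t_n(x)/R,\ t'_n(y)/R)$. Hypotheses 1 and 2 hold by the definition of $E^L$. Hypothesis 3 follows from Lemma 1 at scale $LR$, applied at a visit.

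Hence there are $O(RL^{1-\kappa/4})$ visits, and so $\rho(E^L)\ll L^{-\kappa/4}$, uniformly in $\theta$ and $R$. Only $L\ge L_0(\theta)$ occur. For small $\theta$, therefore, $\sum_L\rho(E^L)<c$. So $b=\mathrm{Id}$ on a set of positive measure, which proves (13).

**Step 4: the cusp sets coincide.** For $\tilde x\in\tilde X$, let $t_n$ and $t_n'$ be the hits of $\pi\tilde x$ and $\pi'\tilde x$. Let $N(t)$ and $N'(t)$ count those in $(0,t]$. Put
$$\mathcal M(\tilde x)=\{j\in\mathbb Z:\ h_{t'_j}\pi'\tilde x\in\Psi(h_{t_0}\pi\tilde x)\}.$$
This set is finite almost everywhere, since almost no orbit is periodic. Equivariance of $\Psi$ gives
$$\mathcal M(h_t\tilde x)=\mathcal M(\tilde x)+N(t)-N'(t).$$
By (13) and ergodicity of the flow on $\tilde X$, it is nonempty almost everywhere.

Apply Lemma 3 to $\varphi=\exp(i\min\mathcal M)$ and the $\tilde\Gamma$-orbits in $\Lambda\cup\Lambda'$. An orbit in the symmetric difference of $\Lambda$ and $\Lambda'$ would have coefficient $\pm1\notin2\pi\mathbb Z$. Thus $\Lambda=\Lambda'$.

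Since $\Gamma$ and $\Gamma'$ are the full stabilizers, $\pi$ and $\pi'$ are now the identity. So (13) says that $\rho$ gives positive mass to the graph of some $T^k$. This graph is invariant, and hence has full measure. ∎

## 6. Joinings of higher order

**Proposition 9.** *A pairwise independent ergodic joining of maps $T_i=T_{\Lambda_i}$ is the product measure.*

*Proof.* By induction, we may assume that there are $p\ge3$ coordinates and that every proper subfamily is independent. Call the joining $\rho$, and write $z=(x_3,\dots,x_p)$.

It suffices to show that $\rho$ is invariant under
$$U_k=T_1^{k_1}\times T_2^{k_2}\times\mathrm{Id}$$
for some $k=(k_1,k_2)\ne0$. Indeed, by Proposition 4 the coordinates with $k_i\ne0$ form an ergodic system under $U_k$. They are therefore independent of the remaining coordinates, which are fixed. Both groups are proper subfamilies, so $\rho$ is the product.

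Take a countable dense family of compactly supported continuous functions $F$. Choose a compact set $\mathcal G$ of positive measure on which the Birkhoff averages of each $F\circ U_k$ converge uniformly. We may assume that its first two coordinates lie in small compact charts $(u,\alpha)$. Define
$$d_N=\max_{i=1,2}\big(N|\Delta u_i|+N^2|\Delta\alpha_i|\big).$$
Then $d_N\le d_{2N}\le4d_N$. The $d_N$-distance between $(x_1,x_2)$ and $(b_1x_1,b_2x_2)$ is comparable to $\max_i\|b_i\|_N$.

Fix a large $A$. Let $E_N$ be the set of points of $\mathcal G$ that have a partner in $\mathcal G$ with the same $z$, at $d_N$-distance in $[A/2,4A]$. We claim that
$$\limsup_{j\to\infty}\rho(E_{2^j})\ge c_1\rho(\mathcal G),\tag{14}$$
with $c_1>0$ absolute.

A set of $d_N$-diameter at most $A$ splits into $C_2$ sets of $d_{2N}$-diameter at most $A$, where $C_2$ is absolute. Define $c_1$ by $C_2^{c_1}=2$. Let $\mathcal H_J$ be the set of points of $\mathcal G$ that lie in $E_{2^j}$ for at most $c_1J$ indices $1\le j\le J$.

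In a $z$-fibre of $\mathcal H_J$, take a maximal set $K_0$ with pairwise $d_{2^J}$-distances greater than $A$. Construct $K_0\supset K_1\supset\dots\supset K_J$, with $K_j$ of $d_{2^j}$-diameter at most $A$, as follows. Take $K_j=K_{j-1}$ if possible, and otherwise keep at least a fraction $1/C_2$ of the points.

In the second case, $K_{j-1}$ has $d_{2^j}$-diameter in $(A,4A]$, so all its points belong to $E_{2^j}$. The set $K_J$ is a single point of $\mathcal H_J$. Hence the second case occurs at most $c_1J$ times, and $|K_0|\le2^J$.

The fibre is therefore covered by $2^J$ balls of $d_{2^J}$-radius $A$. Since $x_1$ is independent of $z$, each ball has conditional measure $O(A^28^{-J})$. Thus $\rho(\mathcal H_J)\to0$, which proves (14).

Now fix $A$ so large that the exceptional sets in Lemma 5 have total measure less than $c_1\rho(\mathcal G)/2$. For infinitely many $N$, there is a point of $E_N$ whose first two coordinates are both $(N,A)$-regular. Apply Lemma 5, with $j=0$, to compare it with its partner.

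One of the two polynomials has supremum $\gg A$ on $(2N,3N]$. For large $A$, (P) shows that $(k_1(n),k_2(n))\neq0$ for at least half of the values of $n$. So this pair takes a constant value $k\ne0$, with $|k|\ll A$, on an interval of length $\gg N/A$.

Average $F$ over this interval along the partner's orbit. Both points lie in $\mathcal G$, so $\rho(F)=\rho(F\circ U_k)+o(1)$. Along a subsequence $k$ is constant, and the required invariance follows. ∎

**Proof of Theorem A.** Every two-coordinate projection of the joining is ergodic. By Proposition 8, dependence of two coordinates is an equivalence relation, and coordinates in the same class differ by powers of $T$. Apply Proposition 9 to one representative from each class. ∎

## 7. Consequences

**Proof of Corollary B.** By Proposition 4, any limit of the laws of $(T^{n_1}x,\dots,T^{n_p}x)$ with $|n_i-n_j|\to\infty$ is a pairwise independent joining. Its ergodic components are also pairwise independent, because $\mu\times\mu$ is ergodic. By Proposition 9 the limit is the product. This proves part 1.

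Part 2 holds for every weakly mixing map with minimal self-joinings [dJR].

For part 3, periodic points and constant functions are covered by the prime number theorem in arithmetic progressions. A non-periodic horocycle orbit is equidistributed [DS], so a non-periodic $x$ is generic for $\mu$ under $T$. It is also generic under each $T^i$, since any limit measure is at most $i\mu$ and $T^i$ is ergodic. If $\mu(f)=0$ and $i\ne j$ are primes, part 2 then gives
$$\frac1N\sum_{n\le N}f(T^{in}x)\overline{f(T^{jn}x)}\to0.$$
By the criterion of [BSZ], a bounded sequence with this property is orthogonal to the Möbius function.

The last assertion is immediate from Theorem A. ∎

**Proof of Theorem C.** Put $R=Q^2$ and $z_n=a_R^{-1}h_{\xi_n}\Lambda$. Then $z_n\in\Sigma$, $Tz_n=z_{n+1}$ and $t_1(z_n)=R(\xi_{n+1}-\xi_n)$. The orbit has minimal period $N_Q\asymp R$.

The heights of the points $a_Rz_n$ are bounded. So by Lemma 1, any $\asymp R$ consecutive points $z_n$ equidistribute for $\mu$. Since $T$ is continuous almost everywhere, every limit of the laws of $(z_{n+n_1},\dots,z_{n+n_p})$ is a self-joining. As $t_1$ is also continuous almost everywhere, it suffices to show that this joining is the product.

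We first record the standard non-divergence bound
$$\#\{n\bmod N_Q:\operatorname{ht}(a_Lz_n)>H\}\ll R/H\qquad(1\le L\le R).\tag{15}$$
To see it, put $Y=R/L$ and take a $\Gamma$-invariant cusp set $\Lambda^*$ representing every cusp. For large $H$, the inequality $\operatorname{ht}(a_Y^{-1}h_\xi\Lambda)>H$ requires a vector $(u,v)\in\Lambda^*$ with
$$0<u\ll(Y/H)^{1/2},\qquad|\xi-v/u|\ll u^{-1}(YH)^{-1/2}.$$
There are $O(U^2)$ slopes per period with $u\le U$. So these $\xi$ have measure $O(1/H)$ per period. The $\xi_n$ are $c_0/R$-separated, and moving $\xi$ by $c_0/R$ changes the height by a bounded factor. This gives (15).

Suppose that the limit joining is not the product. By Theorem A, it gives positive mass to a relation $x_j=T^kx_i$ with $i\ne j$. Put $e=n_j-n_i-k$. Then there is $c>0$ such that, for every $\theta>0$ and all large $Q$ in a subsequence, at least $2cR$ residues $n$ satisfy
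$$z_{n+e}=b_nz_n,\qquad b_n\in B,\qquad\|b_n-\mathrm{Id}\|<\theta.$$
By (15), we can fix $C$ so that, for at least $cR$ of them, both $z=z_n$ and $z=z_{n+e}$ satisfy $\operatorname{ht}(a_Lz)\le CL^{\kappa/4}$ for $1\le L\le R$.

Apply Lemmas 1 and 7 to the pairs $(t_n(z_0),t_n(z_e))$ in windows of length $L$. Among the remaining $n$, only $O(RL^{-\kappa/4})$ have $b_n$ of lifetime $L\le R$. So for small $\theta$, some $b_n$ has lifetime greater than $R$. For this $n$,
$$h_{\xi_{n+e}}\Lambda=b\,h_{\xi_n}\Lambda,\qquad b=a_Rb_na_R^{-1}=\mathrm{Id}+o(1).$$

Reduce $\xi_{n+e}$ modulo the period, and let $v\in\Lambda$ be vertical. Every $h_t$ fixes $v$. So the vector $h_{-\xi_{n+e}}bv$ lies in $\Lambda$ and tends to $v$. By discreteness $bv=v$ for large $Q$, which forces $b=\mathrm{Id}$. Thus $z_{n+e}=z_n$, and $N_Q$ divides $n_j-n_i-k$. This contradicts the hypothesis on the lags. ∎

**Proof of Corollary D.** To the circle of diameter $u^{-2}$ tangent to $\mathbb R$ at $v/u$, attach the vectors $\pm(u,v)$. To the line at height $v^2$, attach $\pm(0,v)$. This correspondence intertwines the Möbius and linear actions.

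By [RZ, §2], $\mathcal P_0$ is a finite union of orbits of horocycles at cusps of a lattice, so it gives a cusp set $\Lambda$. By the first part of the preceding proof, its gap process is $(t_1\circ T^n)_{n\in\mathbb Z}$.

The return time is nonconstant, since $t_1\ge c_0/u$. By Corollary B(2), the gap process generates the whole system. So inequivalent cusp sets give disjoint gap processes, while equivalent ones give the same process.

Finally, two of the circles have disjoint interiors exactly when their vectors have $|\det|\ge1$, with equality for tangency. The family $\mathcal P_0$ contains tangent pairs. So, before normalization, the least nonzero value of $|\det|$ on $\Lambda$ is $1$. A linear equivalence between two such cusp sets therefore has determinant $1$, and it induces a Möbius map carrying $\mathcal P_0$ to $\mathcal P_0'$. ∎

## References

- [ABB] A. Artiles, A. Best, M. Bordignon, *Mixing of the BCZ map*, arXiv:2610.07347.
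- [AC] J. Athreya, Y. Cheung, *A Poincaré section for the horocycle flow on the space of lattices*, IMRN (2014).
- [Ar] A. Artiles, *The return map of the cross section of horizontally short lattice surfaces is weakly mixing*, arXiv:2510.15450.
- [BCZ] F. Boca, C. Cobeli, A. Zaharescu, *A conjecture of R. R. Hall on Farey points*, J. Reine Angew. Math. 535 (2001).
- [BF] C. Burrin, S. Fairchild, *Pairs in discrete lattice orbits with applications to Veech surfaces*, with an appendix by J. Chaika, arXiv (2022).
- [BSZ] J. Bourgain, P. Sarnak, T. Ziegler, *Disjointness of Möbius from horocycle flows*, arXiv:1110.0992.
- [CQ] Y. Cheung, A. Quas, *BCZ map is weakly mixing*, arXiv:2403.14976.
- [dJR] A. del Junco, D. Rudolph, *On ergodic actions whose self-joinings are graphs*, Ergodic Theory Dynam. Systems 7 (1987).
- [DS] S. G. Dani, J. Smillie, *Uniform distribution of horocycle orbits for Fuchsian groups*, Duke Math. J. 51 (1984).
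- [Ha] R. R. Hall, *A note on Farey series*, J. London Math. Soc. (2) 2 (1970).
- [R1] M. Ratner, *Horocycle flows, joinings and rigidity of products*, Ann. of Math. 118 (1983).
- [R2] M. Ratner, *Rigidity of time changes for horocycle flows*, Acta Math. 156 (1986).
- [RZ] Z. Rudnick, X. Zhang, *Gap distributions in circle packings*, arXiv:1509.02989.
- [St] A. Strömbergsson, *On the deviation of ergodic averages for horocycle flows*, J. Mod. Dyn. 7 (2013), 291–328.
- [Ve] W. Veech, *Siegel measures*, Ann. of Math. 148 (1998).
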